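\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Convolutions of two continuous functions]{Absolutely convergent Fourier series are convolutions of two continuous functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact abelian group and let $A(G)$ be the space of functions on $G$ with absolutely convergent Fourier series. A theorem of M.~Riesz says that $A(G)=L^2(G)*L^2(G)$, and the theorem of de Leeuw, Kahane and Katznelson allows one of the two factors to be continuous. We prove that both can be continuous:
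\[
A(G)=C(G)*C(G).
\]
Similarly, every absolutely convergent Taylor series is the Hadamard product of two uniformly convergent Taylor series and, if its norm is small, of two inner functions. As applications we describe the Hadamard products of two Bloch functions and of two functions in mixed norm spaces $H(p,q,\gamma)$ with $2\le p\le\infty$, and we show that every real function close to $1/4$ in $A(\T)$ is the convolution of two indicator functions.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the range of the convolution
\[
f*g(x)=\int_G f(x-y)g(y)\,dy,\qquad \widehat{f*g}=\hat f\,\hat g,
\]
on a compact abelian group $G$ with normalized Haar measure and dual group $\Gamma$. For two classes of functions $X$ and $Y$, the symbol $X*Y$ stands for the set of single products $f*g$ with $f\in X$ and $g\in Y$; no sums or closures are taken. We write $A(G)$ for the space of functions $u$ such that
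\[
\|u\|_A=\sum_{\chi\in\Gamma}|\hat u(\chi)|<\infty.
\]
When $G$ is the circle $\T$ and $f(z)=\sum_{n\ge0}a_nz^n$, $g(z)=\sum_{n\ge0}b_nz^n$, the convolution is the Hadamard product $\sum_{n\ge0}a_nb_nz^n$, which is defined for all analytic functions in the unit disc $\D$.

The classical factorization theorems, associated with Salem, Zygmund, Rudin and Cohen, give $L^1*L^1=L^1$ and $L^1*C=C$ (see \cite{C,R}). They rest on the bounded approximate identity of $L^1$. For more regular factors one has the criterion of M.~Riesz, $L^2*L^2=A$ (see \cite{Ka}). If the same random signs are put on the coefficients of both factors, Khintchine's inequality improves this to $L^p*L^p=A$ for $2\le p<\infty$.

At the endpoint, de Leeuw, Kahane and Katznelson \cite{LKK} proved that every square summable sequence is dominated by the moduli of the Fourier coefficients of a continuous function. Taking $|\hat f|\ge|\hat u|^{1/2}$ and dividing, one gets $C*L^2=A$. Kislyakov \cite{K1} obtained such majorants in the space $U^+$ of uniformly convergent Taylor series, by means of an inequality of Vinogradov \cite{V}. We refer to \cite{K2,KST,N} for later work on this coefficient problem.

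These results leave the following question, which we have not found answered in the literature, even for bounded measurable factors:
\begin{equation}\label{question}
\text{Is every function in $A(G)$ the convolution of two continuous functions?}
\end{equation}
Signs alone are not enough. If $\hat u$ is carried by a lacunary sequence and $|\hat u|^{1/2}\notin\ell^1$, then by Sidon's theorem no bounded $f$ has $|\hat f|=|\hat u|^{1/2}$. Majorants are not enough either: once $f$ has been chosen, $\hat g$ is determined wherever $\hat f\ne0$, and no freedom is left there to make $g$ bounded.

We shall answer \eqref{question} affirmatively in Theorem \ref{main} and Corollary \ref{corG}, with the estimate
\[
\|u\|_A\le\inf\{\|f\|_\infty\|g\|_\infty: f,g\in C(G),\ u=f*g\}\le C\|u\|_A
\]
for an absolute constant $C$. The same theorem covers analytic functions. If $A^+$ denotes the space of absolutely convergent Taylor series, then (see Corollary \ref{corD})
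\[
U^+*U^+=H^\infty*H^\infty=A^+ .
\]

Our method is to correct both factors at the same time. The pair $(\hat f(\chi),\hat g(\chi))$ has to lie on the quadric $xy=\hat u(\chi)$ in $\C^2$. We observe that any point of $\C^2$ is the mean of a random point of this quadric, and that the variance of each coordinate equals the error in the product (see Lemma \ref{twopoint}). As a result, an error of size $\eps$ in $A(G)$ can be removed exactly by changing the factors by $O(\eps^{1/2})$ in $L^p$. We then truncate these changes and repeat. Alternating a random choice with a truncation is the idea of \cite{LKK}; the new ingredient is a random choice that solves a nonlinear equation at every frequency.

There are six sections. Section 2 collects the truncation estimates, and Section 3 contains the random correction. The factorization theorem is proved in Section 4, where we also see that convolution is an open mapping onto $A(G)$. In Section 5 we determine the set $H(p_1,q_1,\gamma_1)*H(p_2,q_2,\gamma_2)$ for $p_1,p_2\ge2$ (see Theorem \ref{mixed}). Section 6 treats factors of constant modulus, namely inner functions (Theorem \ref{inner}) and, after an affine change, indicator functions (Theorem \ref{sets}).

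In what follows $\|\cdot\|_p$ is the norm of $L^p$ or $\ell^p$, as the context indicates, and products of families of numbers are taken term by term. Constants called $C$ need not be the same in different formulas, and $a\approx b$ means that $a/b$ lies between two positive constants depending only on the exponents involved.

\section{Preliminaries on truncation}

For $E\subset\Gamma$ we denote by $L^2_E$, $A_E$ and $\mathcal P_E$ the spaces of square integrable functions, of functions in $A(G)$ and of trigonometric polynomials whose Fourier coefficients vanish outside $E$.

\begin{defn}
A Banach space $X\subset L^2_E$ with $\|f\|_2\le\|f\|_X$ is a truncation space for $E$, with constant $K>0$, if for every $h\in\mathcal P_E$ and every $\lambda>0$ there is $f\in X$ such that
\begin{equation}\label{trunc}
\|f\|_X\le\lambda,\qquad \|h-f\|_2\le K\lambda^{-2}\|h\|_{12}^3 .
\end{equation}
\end{defn}

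Estimates of this kind underlie \cite{LKK} and \cite{K1}. We derive them in the form \eqref{trunc}, since the power of $\lambda$ will matter.

\begin{lem}\label{truncC}
$C(G)$ is a truncation space for $\Gamma$ with constant $1$.
\end{lem}

\begin{proof}
Put $f=h$ where $|h|\le\lambda$ and $f=\lambda h/|h|$ elsewhere. Then $f$ is continuous, $|f|\le\lambda$ and $|h-f|\le\lambda^{-2}|h|^3$. Hence
$\|h-f\|_2\le\lambda^{-2}\|h\|_6^3\le\lambda^{-2}\|h\|_{12}^3$.
\end{proof}

We write $\N=\{0,1,2,\dots\}$, and $\mathcal A(\D)$, $\mathcal A(\D^2)$ for the disc and bidisc algebras. The Banach space $U^+$ consists of the functions in $\mathcal A(\D)$ whose Taylor polynomials $S_Nf$ converge uniformly on $\overline\D$, with the norm $\|f\|_U=\sup_N\|S_Nf\|_\infty$.

We need the following consequence of Vinogradov's weak type inequality \cite{V}: for $0<r<1$ there is a constant $V_r$ such that
\begin{equation}\label{vino}
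\Big\|\sum_{n=0}^\infty\Phi(\zeta^n)z^n\Big\|_{H^r}\le V_r\|\Phi\|,\qquad \Phi\in(U^+)^* .
\end{equation}

\begin{lem}\label{truncU}
$U^+$ and $\mathcal A(\D)$ are truncation spaces for $\N$.
\end{lem}

\begin{proof}
Since $\|f\|_2\le\|f\|_\infty\le\|f\|_U$, it is enough to consider $U^+$. Let $h\ne0$ be an analytic polynomial. Let $h_0$ be its nearest point in the $H^2$-closure of $\{f:\|f\|_U\le\lambda\}$, and put $d=\|h-h_0\|_2$. If $d=0$ there is nothing to prove. Otherwise set
\[
\varphi=\frac{h-h_0}{d},\qquad \nu=\sup\{|\langle f,\varphi\rangle|:\|f\|_U\le1\}>0 .
\]
The nearest point satisfies $\re\langle h_0,\varphi\rangle=\lambda\nu$, so $\re\langle h,\varphi\rangle=d+\lambda\nu$. Applying \eqref{vino} to $\Phi=\langle\cdot,\varphi\rangle$ we get $\|\varphi\|_{8/9}\le V\nu$, where $V=V_{8/9}$. As $\|\varphi\|_2=1$ and $\frac{11}{12}=\frac23\cdot\frac98+\frac13\cdot\frac12$, H\"older's inequality gives
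\[
d+\lambda\nu\le\|h\|_{12}\|\varphi\|_{12/11}\le\|h\|_{12}(V\nu)^{2/3}.
\]
Dropping $d$ we find $\nu^{1/3}\le V^{2/3}\|h\|_{12}/\lambda$. Dropping $\lambda\nu$ we then obtain $d\le V^2\lambda^{-2}\|h\|_{12}^3$. Thus \eqref{trunc} holds with $K=2V^2$.
\end{proof}

For $\mathcal A(\D)$ alone, the same proof works with \eqref{vino} replaced by the classical fact that Cauchy transforms of measures belong to $H^r$ for $r<1$ (see \cite{D}).

In two variables we use the theorem of Kislyakov and Xu \cite{KX} that the couple $(H^2(\T^2),H^\infty(\T^2))$ is $K$-closed in $(L^2,L^\infty)$. This means that there is a constant $\kappa$ with the following property: if $h\in H^2(\T^2)$ and $h_1\in L^\infty(\T^2)$, then some $k\in H^\infty(\T^2)$ satisfies $\|k\|_\infty\le\kappa\|h_1\|_\infty$ and $\|h-k\|_2\le\kappa\|h-h_1\|_2$.

\begin{lem}\label{truncB}
$\mathcal A(\D^2)$ is a truncation space for $\N^2$.
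\end{lem}

\begin{proof}
Let $h\ne0$ be an analytic polynomial. Take for $h_1$ its truncation at the level $\lambda/\kappa$, as in Lemma \ref{truncC}, and let $k$ be as above. For $r<1$ close to $1$, the function $f(z)=k(rz)$ satisfies \eqref{trunc} with $K=2\kappa^3$.
\end{proof}

\section{The equation \texorpdfstring{$xy=c$}{xy=c}}

The first lemma finds a real line through a given point of $\C^2$ that meets a given quadric on both sides of the point.

\begin{lem}\label{twopoint}
Let $x,y,w\in\C$ with $w\ne0$. There exist $s,t\in\C$ with $|s|=|t|=|w|^{1/2}$ and a number $0<\rho\le1$ such that
\begin{equation}\label{line}
(x+\tau s)(y+\tau t)=xy+w
\end{equation}
both for $\tau=-\rho$ and for $\tau=1/\rho$.
\end{lem}

\begin{proof}
Fix a square root $\sigma$ of $w$. For $\omega\in\T$ put $s=\sigma\omega$, $t=\sigma\bar\omega$ and $\beta(\omega)=(xt+ys)/w$. Since $st=w$, equation \eqref{line} is equivalent to
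\[
\tau^2+\beta(\omega)\tau-1=0 .
\]
The function $\beta$ is continuous and $\beta(-\omega)=-\beta(\omega)$, so $\im\beta$ vanishes at some $\omega$. Changing $\omega$ to $-\omega$ if necessary, we have $\beta(\omega)\le0$. The two roots are then real, their product is $-1$ and their sum is nonnegative. Hence they are $-\rho$ and $1/\rho$ for some $0<\rho\le1$.
\end{proof}

Note that the random variable $\tau$ with
\begin{equation}\label{law}
\mathbb P(\tau=-\rho)=\frac1{1+\rho^2},\qquad \mathbb P(\tau=1/\rho)=\frac{\rho^2}{1+\rho^2}
\end{equation}
satisfies $\E\tau=0$, $\E\tau^2=1$ and $|\tau|\le1/\rho$. Its higher moments are large when $\rho$ is small. In that case, however, the root $-\rho$ is so close to $0$ that it can be used without any randomness. The next proof separates these two situations.

\begin{prop}\label{Lp}
There is an absolute constant $B$ with the following property. Let $a,b,w$ be complex families indexed by $E\subset\Gamma$, where $w$ has finite support and $\|w\|_1\le\eps$ for some $\eps>0$. Then there are $h,k\in\mathcal P_E$ such that
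\[
(a+\hat h)(b+\hat k)=ab+w,\qquad \|h\|_{12},\ \|k\|_{12}\le B\eps^{1/2}.
\]
\end{prop}

\begin{proof}
Let $J$ be the support of $w$. For $\chi\in J$, let $s_\chi,t_\chi,\rho_\chi$ be given by Lemma \ref{twopoint} applied to $a_\chi,b_\chi,w_\chi$. For any choice of $\tau_\chi\in\{-\rho_\chi,1/\rho_\chi\}$, the polynomials
\[
h=\sum_{\chi\in J}\tau_\chi s_\chi\chi,\qquad k=\sum_{\chi\in J}\tau_\chi t_\chi\chi
\]
satisfy the required identity. To control their norms, put
\[
J_1=\{\chi\in J:|s_\chi|>\rho_\chi\eps^{1/2}\},\qquad J_2=J\setminus J_1,
\]
and write $h=h_1+h_2$, $k=k_1+k_2$ accordingly.

On $J_1$ we take $\tau_\chi=-\rho_\chi$. Since $|s_\chi|^2=|t_\chi|^2=|w_\chi|$,
\begin{equation}\label{det}
\|h_1\|_\infty,\ \|k_1\|_\infty\le\sum_{\chi\in J_1}\rho_\chi|s_\chi|\le\eps^{-1/2}\sum_{\chi\in J_1}|w_\chi|\le\eps^{1/2}.
\end{equation}

On $J_2$ we take independent random variables $\tau_\chi$ with the laws \eqref{law}. Fix $x\in G$ and put $\xi_\chi=\eps^{-1/2}\tau_\chi\re(s_\chi\chi(x))$. These variables are independent and have mean zero. Moreover $|\xi_\chi|\le1$ by the definition of $J_2$, and $\sum_{\chi\in J_2}\E\xi_\chi^2\le1$. From $e^v\le1+v+v^2$ for $|v|\le1$ we obtain
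\[
\E\exp\Big(\pm\sum_{\chi\in J_2}\xi_\chi\Big)\le\prod_{\chi\in J_2}(1+\E\xi_\chi^2)\le e .
\]
As $v^{12}\le12!\cosh v$, it follows that $\E|\re h_2(x)|^{12}\le12!\,e\,\eps^6$. The same argument applies to $\im h_2$, $\re k_2$ and $\im k_2$. Integrating over $G$,
\[
\E\big(\|h_2\|_{12}^{12}+\|k_2\|_{12}^{12}\big)\le C\eps^6
\]
with $C$ absolute. We choose an outcome for which this sum does not exceed its mean, and combine the resulting bound with \eqref{det}.
\end{proof}

\section{Factorization of absolutely convergent series}

We first show that an approximate factorization can be made exact by small changes in the norm of $X$.

\begin{prop}\label{perturb}
Let $X$ be a truncation space for $E$ with constant $K$. There is $C_X$, depending only on $K$, such that the following holds. If $a,b\in\ell^2(E)$, $c\in\ell^1(E)$ and $0<\eps\le1$ satisfy
\[
\|a\|_2\le1,\qquad\|b\|_2\le1,\qquad\|c-ab\|_1\le\eps,
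\]
then there are $f,g\in X$ with
\[
(a+\hat f)(b+\hat g)=c,\qquad \|f\|_X,\ \|g\|_X\le C_X\eps^{1/4}.
\]
\end{prop}

\begin{proof}
With $B$ as in Proposition \ref{Lp}, set
\[
M=2B+3,\qquad L=(64MKB^3)^{1/2},\qquad \eps_j=16^{-j}\eps .
\]
Starting from $a^{(0)}=a$ and $b^{(0)}=b$, we construct $f_j,g_j\in X$ of norm at most $L\eps_j^{1/4}$ in such a way that the families
\[
a^{(j+1)}=a^{(j)}+\hat f_j,\qquad b^{(j+1)}=b^{(j)}+\hat g_j
\]
satisfy, for all $j\ge0$,
\begin{equation}\label{ind}
\|c-a^{(j)}b^{(j)}\|_1\le\eps_j,\qquad
\|a^{(j)}\|_2,\ \|b^{(j)}\|_2\le1+(B+1)\sum_{0\le i<j}4^{-i}.
\end{equation}
The last quantity never exceeds $M$, and \eqref{ind} holds for $j=0$.

Assume \eqref{ind} for some $j$. Let $w$ be the restriction of $c-a^{(j)}b^{(j)}$ to a finite set so large that
\begin{equation}\label{tail}
\|c-a^{(j)}b^{(j)}-w\|_1\le\eps_j/32 .
\end{equation}
Proposition \ref{Lp} provides $h,k\in\mathcal P_E$ with
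\[
(a^{(j)}+\hat h)(b^{(j)}+\hat k)=a^{(j)}b^{(j)}+w,\qquad\|h\|_{12},\ \|k\|_{12}\le B\eps_j^{1/2}.
\]
Applying \eqref{trunc} to $h$ and $k$ with $\lambda=L\eps_j^{1/4}$, we get $f_j,g_j\in X$ of norm at most $L\eps_j^{1/4}$ such that
\begin{equation}\label{close}
\|h-f_j\|_2,\ \|k-g_j\|_2\le\frac{KB^3\eps_j^{3/2}}{L^2\eps_j^{1/2}}=\frac{\eps_j}{64M}.
\end{equation}
In particular $h,k,f_j,g_j$ have $L^2$-norm at most $(B+1)4^{-j}$. This gives the second part of \eqref{ind} for $j+1$, and also $\|b^{(j)}+\hat k\|_2\le M$. Furthermore,
\[
a^{(j)}b^{(j)}+w-a^{(j+1)}b^{(j+1)}
=(\hat h-\hat f_j)(b^{(j)}+\hat k)+a^{(j+1)}(\hat k-\hat g_j).
\]
By \eqref{close} and the Cauchy--Schwarz inequality, the right-hand side has $\ell^1$-norm at most $\eps_j/32$. Together with \eqref{tail}, this gives the first part of \eqref{ind} for $j+1$.

Since $\sum_jL\eps_j^{1/4}=2L\eps^{1/4}$, the series $f=\sum_jf_j$ and $g=\sum_jg_j$ converge in $X$ and their sums have norm at most $2L\eps^{1/4}$. They also converge in $L^2$, so letting $j\to\infty$ in \eqref{ind} yields $(a+\hat f)(b+\hat g)=c$.
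\end{proof}

The main result follows at once.

\begin{thm}\label{main}
Let $X$ be a truncation space for $E$ and let $u\in L^1(G)$. The following conditions are equivalent.
\begin{enumerate}[(i)]
\item $u\in A_E$.
\item $u=f*g$ for some $f,g\in X$.
\item $u=f*g$ for some $f,g\in L^2_E$.
\end{enumerate}
In (ii) one can take $\|f\|_X,\|g\|_X\le C_X\|u\|_A^{1/2}$. Moreover, convolution is an open mapping from $X\times X$ onto $A_E$.
\end{thm}

\begin{proof}
(i) $\Longrightarrow$ (ii) By homogeneity we may assume $\|u\|_A=1$. Apply Proposition \ref{perturb} with $a=b=0$, $c=\hat u$ and $\eps=1$.

(ii) $\Longrightarrow$ (iii) This holds because $X\subset L^2_E$.

(iii) $\Longrightarrow$ (i) The Cauchy--Schwarz inequality gives $\|f*g\|_A\le\|f\|_2\|g\|_2$.

For the last assertion, let $f_0,g_0\in X$ and take $R>0$ with $\|f_0\|_2,\|g_0\|_2\le R$. Suppose that $u\in A_E$ and $\|u-f_0*g_0\|_A\le\eps\le R^2$, where $\eps>0$. Proposition \ref{perturb}, applied to $\hat f_0/R$, $\hat g_0/R$ and $\hat u/R^2$, shows that $u=f*g$ with
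\[
\|f-f_0\|_X,\ \|g-g_0\|_X\le C_XR^{1/2}\eps^{1/4}.\qedhere
\]
\end{proof}

\begin{cor}\label{corG}
For every compact abelian group $G$ we have $A(G)=C(G)*C(G)$, and the factors of $u$ can be chosen with $\|f\|_\infty,\|g\|_\infty\le C\|u\|_A^{1/2}$, where $C$ is absolute.

If $G=\T$, one can require in addition that the Fourier series of $f$ and $g$ converge uniformly, that $|\hat f(0)|=|\hat g(0)|$, and that $f$ and $g$ be real when $u$ is real.
\end{cor}

\begin{proof}
The first part follows from Theorem \ref{main} and Lemma \ref{truncC}. For the second, use Lemma \ref{truncU} to write
\[
\sum_{n=0}^\infty\hat u(\pm(n+1))z^n=f_\pm*g_\pm(z),\qquad f_\pm,g_\pm\in U^+,
\]
and let $\hat u(0)=\alpha\beta$ with $|\alpha|=|\beta|$. Put
\[
f(\zeta)=\alpha+\zeta f_+(\zeta)+\bar\zeta f_-(\bar\zeta),\qquad
g(\zeta)=\beta+\zeta g_+(\zeta)+\bar\zeta g_-(\bar\zeta).
\]
If $u$ is real we take $\alpha,\beta$ real, $f_-(z)=\overline{f_+(\bar z)}$ and $g_-(z)=\overline{g_+(\bar z)}$.
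\end{proof}

\begin{cor}\label{corD}
If $U^+\subset X\subset H^2$ and $U^+\subset Y\subset H^2$, then $X*Y=A^+$. In particular,
\[
U^+*U^+=\mathcal A(\D)*\mathcal A(\D)=H^\infty*H^\infty=BMOA*BMOA=A^+ .
\]
Likewise, $\mathcal A(\D^2)*\mathcal A(\D^2)$ is the space of double power series with summable coefficients.
\end{cor}

\begin{proof}
Combine Theorem \ref{main} with Lemmas \ref{truncU} and \ref{truncB}.
\end{proof}

There is also a version for polynomials, to be used in the next section.

\begin{cor}\label{corP}
Let $I\subset\N$ be a finite interval and $u\in\mathcal P_I$. Then $u=P*Q$ with $P,Q\in\mathcal P_I$ and $\|P\|_\infty,\|Q\|_\infty\le C\|u\|_A^{1/2}$, where $C$ is absolute.
\end{cor}

\begin{proof}
Write $u=f*g$ as in Theorem \ref{main} with $X=U^+$, and discard the coefficients of $f$ and $g$ outside $I$. The resulting polynomials are bounded by $2\|f\|_U$ and $2\|g\|_U$.
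\end{proof}

\begin{cor}
Let $m\ge2$. A function $u\in L^1(\T)$ is the convolution of $m$ continuous functions if and only if $\hat u\in\ell^{2/m}$.
\end{cor}

\begin{proof}
Necessity follows from H\"older's inequality. For sufficiency we use induction, the case $m=2$ being Corollary \ref{corG}. If $m\ge3$, the theorem of \cite{LKK} gives $f\in C(\T)$ with $|\hat f|\ge|\hat u|^{1/m}$. The sequence $\hat u/\hat f$, defined as $0$ where $\hat u=0$, belongs to $\ell^{2/(m-1)}\subset\ell^1$, and the inductive hypothesis applies to it.
\end{proof}

\begin{rem}
It is trivial that each element of $A^+$ is a sum $\sum_n f_n*g_n$ with $\sum_n\|f_n\|_\infty\|g_n\|_\infty<\infty$. Sums of this type define the tensor products studied in \cite{BP}. In general they cannot be reduced to one term. For instance, Hardy's inequality gives $\sum_k|\hat u(k)|^{1/2}/(k+1)<\infty$ for $u\in H^1*H^1$. This fails for $u=\sum_{n\ge2}n^{-2}W_n*W_n$, where $W_n$ is an analytic de la Vall\'ee Poussin polynomial with $\|W_n\|_1\le3$, $\hat W_n\ge0$ and $\hat W_n=1$ on $[2^{n-1},2^n)$.
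\end{rem}

\section{Hadamard products of mixed norm spaces}

For $0<p,q\le\infty$ and $\gamma>0$, the space $H(p,q,\gamma)$ is formed by the analytic functions $f$ in $\D$ for which
\[
(1-r)^\gamma M_p(f,r)\in L^q\Big((0,1),\frac{dr}{1-r}\Big),
\]
where $M_p(f,r)$ is the norm of $f(r\,\cdot)$ in $L^p(\T)$. Put $I_0=\{0\}$ and $I_n=[2^{n-1},2^n)\cap\N$ for $n\ge1$. For nonnegative numbers $\alpha_k$ one has
\begin{equation}\label{positive}
\Big\|(1-r)^\gamma\sum_{k=0}^\infty\alpha_kr^k\Big\|_{L^q(\frac{dr}{1-r})}
\approx\Big\|\Big(2^{-n\gamma}\sum_{k\in I_n}\alpha_k\Big)_{n\ge0}\Big\|_{\ell^q};
\end{equation}
see \cite{MP} for $q<\infty$, the case $q=\infty$ being elementary. The next theorem identifies the set of Hadamard products with a weighted sequence space of the type introduced by Kellogg \cite{Ke}.

\begin{thm}\label{mixed}
Let $2\le p_1,p_2\le\infty$, $0<q_1,q_2\le\infty$ and $\gamma_1,\gamma_2>0$. Put $1/q=1/q_1+1/q_2$ and $\gamma=\gamma_1+\gamma_2$. For $u(z)=\sum_{k\ge0}c_kz^k$ analytic in $\D$, the following conditions are equivalent.
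\begin{enumerate}[(i)]
\item $u\in H(\infty,q_1,\gamma_1)*H(\infty,q_2,\gamma_2)$.
\item $u\in H(p_1,q_1,\gamma_1)*H(p_2,q_2,\gamma_2)$.
\item The sequence $t_n=2^{-n\gamma}\sum_{k\in I_n}|c_k|$ belongs to $\ell^q$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\Delta_nf=\sum_{k\in I_n}\hat f(k)z^k$.

(i) $\Longrightarrow$ (ii) The means $M_p$ increase with $p$.

(ii) $\Longrightarrow$ (iii) We have $u=f*g$ with $f\in H(2,q_1,\gamma_1)$ and $g\in H(2,q_2,\gamma_2)$. Since $M_2^2(f,r)=\sum_k|\hat f(k)|^2r^{2k}$, formula \eqref{positive} with the parameters $q_1/2$ and $2\gamma_1$ shows that $(2^{-n\gamma_1}\|\Delta_nf\|_2)\in\ell^{q_1}$. In the same way $(2^{-n\gamma_2}\|\Delta_ng\|_2)\in\ell^{q_2}$. Now use $\|\Delta_nu\|_A\le\|\Delta_nf\|_2\|\Delta_ng\|_2$ and H\"older's inequality.

(iii) $\Longrightarrow$ (i) Write $t_n=t_n't_n''$ with nonnegative sequences $(t_n')\in\ell^{q_1}$ and $(t_n'')\in\ell^{q_2}$. By Corollary \ref{corP}, after moving a scalar from one factor to the other, $\Delta_nu=P_n*Q_n$ with $P_n,Q_n\in\mathcal P_{I_n}$ and
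\[
\|P_n\|_\infty\le C2^{n\gamma_1}t_n',\qquad\|Q_n\|_\infty\le C2^{n\gamma_2}t_n''.
\]
The functions $f=\sum_nP_n$ and $g=\sum_nQ_n$ are analytic in $\D$, and $f*g=u$ because the intervals $I_n$ are disjoint. The maximum principle gives
\[
M_\infty(f,r)\le\sum_{n=0}^\infty\|P_n\|_\infty\,r^{\min I_n}.
\]
Hence $f\in H(\infty,q_1,\gamma_1)$ by \eqref{positive}, and similarly $g\in H(\infty,q_2,\gamma_2)$.
\end{proof}

Let $Df=(zf)'$. For $0\le\alpha<1$ we denote by $\Lambda_\alpha$ the space of analytic functions with $Df\in H(\infty,\infty,1-\alpha)$. Thus $\Lambda_0$ is the Bloch space and, for $\alpha>0$, $\Lambda_\alpha$ is the analytic Lipschitz class of order $\alpha$ (see \cite[Chapter 5]{D}).

\begin{cor}
Let $0\le\alpha,\beta<1$. Then $\sum_kc_kz^k\in\Lambda_\alpha*\Lambda_\beta$ if and only if
\[
\sum_{k\in I_n}|c_k|=O(2^{-n(\alpha+\beta)}).
\]
In particular, a power series is the Hadamard product of two Bloch functions if and only if $\sup_n\sum_{k\in I_n}|c_k|<\infty$.
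\end{cor}

\begin{proof}
The operator $D$ multiplies the $k$th coefficient by $k+1$, so it is invertible and $D^2(f*g)=Df*Dg$. Apply Theorem \ref{mixed} to $\sum_k(k+1)^2c_kz^k$.
\end{proof}

\section{When the factors have modulus one}

We now give up continuity and ask for unimodular factors. The idea is to add rapidly oscillating terms that push the modulus towards $1$, as in Aleksandrov's construction of inner functions \cite{A}. Such terms change the convolution very little, and Proposition \ref{perturb} restores it exactly.

In this section $Y$ is either $\mathcal A(\D)$ or the space of real continuous functions on $\T$.

\begin{lem}\label{restore}
Let $F,H\in Y$ with $\|F\|_\infty,\|H\|_\infty\le1$. Let $u\in Y\cap A(\T)$ and $0<\eps\le1$ satisfy $\hat u(0)=\hat F(0)\hat H(0)$ and $\|u-F*H\|_A\le\eps$. Then there are $v,w\in Y$ of mean zero such that
\[
(F+v)*(H+w)=u,\qquad\|v\|_\infty,\ \|w\|_\infty\le C\eps^{1/4},
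\]
where $C$ is absolute.
\end{lem}

\begin{proof}
Apply Proposition \ref{perturb} with $X=\mathcal A(\D)$ to the sequences $\hat F(n+1)$, $\hat H(n+1)$ and $\hat u(n+1)$, $n\ge0$, and call the resulting functions $f$ and $g$. In the analytic case take $v=zf$ and $w=zg$. In the real case take $v=2\re(zf)$ and $w=2\re(zg)$; the identities for the negative coefficients follow by conjugation.
\end{proof}

\begin{prop}\label{unimod}
Let $f_0,g_0\in Y$ with $\|f_0\|_\infty,\|g_0\|_\infty<1$. There are $f,g$ in the $L^2$-closure of $Y$ such that $|f|=|g|=1$ almost everywhere and
\[
f*g=f_0*g_0,\qquad\hat f(0)=\hat f_0(0),\qquad\hat g(0)=\hat g_0(0).
\]
\end{prop}

\begin{proof}
Put $u=f_0*g_0$. We construct $f_j,g_j\in Y$ with $\|f_j\|_\infty,\|g_j\|_\infty<1$, with $f_j*g_j=u$, and with the same means as $f_0$ and $g_0$.

Given $f_j$ and $g_j$, choose real trigonometric polynomials $P$ and $Q$ with
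\[
\frac{1-|f_j|}4\le P\le\frac{1-|f_j|}2,\qquad\frac{1-|g_j|}4\le Q\le\frac{1-|g_j|}2
\]
on $\T$. Let $\phi_j=\zeta^NP$ and $\psi_j=\zeta^{2N}Q$ in the analytic case, and let $\phi_j,\psi_j$ be the real parts of these functions in the real case. There is $0<\delta\le2^{-j}$, independent of $N$, such that
\[
\|f_j+\phi_j\|_\infty,\ \|g_j+\psi_j\|_\infty\le1-2\delta .
\]
For all large $N$, the polynomials $\phi_j$ and $\psi_j$ belong to $Y$ and have mean zero, their spectra are disjoint from each other and from those of the earlier $\phi_i,\psi_i$, and
\begin{equation}\label{gain}
\|1-|f_j|\|_2\le4\sqrt2\,\|\phi_j\|_2,\qquad\|1-|g_j|\|_2\le4\sqrt2\,\|\psi_j\|_2 .
\end{equation}
For such $N$ we have $\phi_j*\psi_j=0$, and therefore
\[
\|(f_j+\phi_j)*(g_j+\psi_j)-u\|_A\le\|f_j*\psi_j\|_A+\|\phi_j*g_j\|_A .
\]
The right-hand side tends to $0$ as $N\to\infty$, by the Riemann--Lebesgue lemma. We fix $N$ so large that Lemma \ref{restore} provides $v_j,w_j\in Y$, of mean zero and bounded by $\delta$, for which
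\[
f_{j+1}=f_j+\phi_j+v_j,\qquad g_{j+1}=g_j+\psi_j+w_j
\]
satisfy $f_{j+1}*g_{j+1}=u$. This completes the construction.

The sums $\sum_{i<j}\phi_i=f_j-f_0-\sum_{i<j}v_i$ are bounded by $4$ and their terms are orthogonal, so $\sum_i\|\phi_i\|_2^2\le16$. Hence $f_j$ converges in $L^2$ to some $f$, and \eqref{gain} gives $|f|=1$ almost everywhere. The same applies to $g_j$. The means and the identity $f_j*g_j=u$ pass to the limit.
\end{proof}

\begin{thm}\label{inner}
There is an absolute constant $\eta>0$ such that every $u\in A^+$ with $\|u\|_A\le\eta$ is the Hadamard product of two inner functions.
\end{thm}

\begin{proof}
If $\eta$ is small, Theorem \ref{main} gives $u=f_0*g_0$ with $f_0,g_0$ in the open unit ball of $\mathcal A(\D)$. The functions provided by Proposition \ref{unimod} belong to $H^2$ and have unimodular boundary values, so they are inner.
\end{proof}

\begin{rem}
The condition $\|u\|_A\le1$ is necessary in Theorem \ref{inner}, but it is not sufficient. Indeed, if $f,g$ lie in the unit ball of $H^\infty$ and $f*g=t(1+z)$ with $t>0$, the Schwarz--Pick lemma gives
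\[
t\le(1-|f(0)|^2)(1-|g(0)|^2)\le(1-t)^2 .
\]
Since $t\le1$, this forces $\|f*g\|_A=2t\le3-\sqrt5$.
\end{rem}

\begin{thm}\label{sets}
A real function $u$ on $\T$ is of the form $\mathbf 1_S*\mathbf 1_T$, with $S,T\subset\T$ measurable, in each of the following cases.
\begin{enumerate}[(i)]
\item $u$ is the convolution of two continuous functions with values in $(0,1)$.
\item $u\in A(\T)$ and $\|u-\frac14\|_A\le\eta'$, where $\eta'>0$ is an absolute constant.
\end{enumerate}
\end{thm}

\begin{proof}
(i) We can write $4u=(1+f_0)*(1+g_0)$, where $f_0,g_0$ are real, continuous and of supremum norm less than $1$. Proposition \ref{unimod} gives functions $f,g$ with values $\pm1$ that have the same means and the same convolution as $f_0,g_0$. Then $4u=(1+f)*(1+g)$, and we take $S=\{f=1\}$ and $T=\{g=1\}$.

(ii) By Corollary \ref{corG}, $u-\hat u(0)=v*w$, where $v,w$ are real continuous functions of mean zero bounded by $C\sqrt{\eta'}$. Hence
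\[
u=(2\hat u(0)+v)*(\tfrac12+w).
\]
If $\eta'$ is small, both factors take their values in $(0,1)$, and (i) applies.
\end{proof}

\begin{cor}
A real function on $\T$ belongs to $A(\T)$ if and only if it has the form $\alpha+\beta\,\mathbf 1_S*\mathbf 1_T$ for some real numbers $\alpha,\beta$ and measurable sets $S,T\subset\T$.
\end{cor}

\begin{proof}
If $u\in A(\T)$ is real, apply Theorem \ref{sets} to $\frac14+tu$ with $t>0$ small. The converse follows from $L^2*L^2\subset A(\T)$.
\end{proof}

\end{document}
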